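\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newcommand{\Sym}{\mathop{\mathrm{Sym}}}
\newcommand{\Alt}{\mathop{\mathrm{Alt}}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Tr}{\mathop{\mathrm{Tr}}}
\newcommand{\cov}{\mathop{\mathrm{cov}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title[Jordan's theorem for sets]{A Jordan theorem for sharply $4$-transitive sets of permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the degree of a finite sharply $4$-transitive set of permutations is bounded by an absolute constant. It follows that, with finitely many exceptions, a sharply $t$-transitive set with $t\geq 4$ is a symmetric group or a coset of an alternating group. Thus, in large degree, Jordan's theorem of 1872 on sharply multiply transitive groups holds without any assumption of closure under composition. Equivalently, when $n$ is large and $4\leq t\leq n-3$, the derangement graph of $\Sym(n)$ on ordered $t$-tuples has no clique whose size equals the degree of the action.
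\end{abstract}

\maketitle

\section{General results}\label{sec:general}

In 1872 Jordan~\cite{Jordan} determined the finite sharply $t$-transitive groups with $t\geq 4$. They are $\Sym(t)$, $\Sym(t+1)$ and $\Alt(t+2)$, together with the Mathieu groups $M_{11}$ for $t=4$ and $M_{12}$ for $t=5$. Sharp transitivity makes sense for an arbitrary set of permutations, and this paper deals with the extension of Jordan's theorem to sets.

Let $\Omega$ be a finite set of cardinality $n\geq t$. A subset $S$ of $\Sym(\Omega)$ is \emph{sharply $t$-transitive}, of \emph{degree} $n$, if for any two $t$-tuples of distinct elements of $\Omega$ exactly one member of $S$ maps the first to the second. For $t=1,2,3$ these sets correspond to Latin squares, affine planes and Minkowski planes respectively, and they exist in infinitely many degrees. Our main theorem shows that this stops at $t=4$.

\begin{theorem}\label{main}
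There is an absolute constant $n_0$ with the following property. Let $n>n_0$, let $t\geq 4$ and let $S$ be a sharply $t$-transitive subset of $\Sym(n)$. Then either $t\geq n-1$ and $S=\Sym(n)$, or $t=n-2$ and $S$ is a coset of $\Alt(n)$. In particular, sharply $4$-transitive sets exist in only finitely many degrees.
\end{theorem}

The proof uses finite geometry and spectral graph theory, and no group theory. We first describe where the problem comes from.

\subsection{Cliques in derangement graphs}

The \emph{derangement graph} of a transitive group $G$ of degree $m$ has vertex set $G$, with $g$ joined to $h$ when $gh^{-1}$ has no fixed point. Its cocliques are the \emph{intersecting sets} of $G$. Its cliques have size at most $m$, and those of size $m$ are the sharply transitive subsets of $G$. If such a subset exists, then by the clique-coclique bound no intersecting set is larger than a point stabiliser. This is the first reduction in the Erd\H{o}s-Ko-Rado theorem for $2$-transitive groups of Meagher, Spiga and Tiep~\cite{MST}.

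The argument goes back to Deza and Frankl~\cite{DF}, who applied it to $\Sym(n)$ acting on ordered $t$-tuples. They showed that, \emph{if} a sharply $t$-transitive set of degree $n$ exists, then a family of permutations pairwise agreeing in at least $t$ places has at most $(n-t)!$ members. The coclique side of this problem is now settled for large $n$, by Ellis, Friedgut and Pilpel~\cite{EFP} for fixed $t$ and by Keller, Kupavskii, Lifshitz and Sheinfeld~\cite{KKLS} for all $t$. Theorem~\ref{main} concerns the clique side.

It can also be stated for permutation codes. Let $M(n,d)$ be the largest size of a subset of $\Sym(n)$ with minimum Hamming distance at least $d$. Then $M(n,d)\leq n!/(d-1)!$, with equality exactly when there is a sharply $(n-d+1)$-transitive set of degree $n$; see~\cite{DF,MN}.

\begin{corollary}\label{cor:codes}
If $n>n_0$ and $4\leq d\leq n-3$, then $M(n,d)<n!/(d-1)!$.
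\end{corollary}

Earlier non-existence results fall into three groups. The first consists of numerical conditions. A sharply $t$-transitive set yields a projective plane of order $n-t+2$, to which the Bruck-Ryser theorem applies, and packing arguments bound $t$ in terms of $n-t$; see Quistorff~\cite{Qui1,Qui2}. The second concerns even $n-t$, where Heise's classification~\cite{Heise} of the Minkowski planes of even order is available. No such classification is known in odd order.

The third group assumes some algebraic structure. Bonisoli and Quattrocchi~\cite{BQ} proved that a sharply $t$-transitive set with $t\geq 4$ which contains the identity and is closed under inversion is a group; this is the closest predecessor of Theorem~\ref{main}. Sharply transitive and sharply $2$-transitive subsets of many specific groups have also been excluded, see for instance~\cite{BM,GM,MN,ONan}. None of these results bounds the degree of an arbitrary sharply $t$-transitive set for any fixed $t$.

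\subsection{A conjecture suggested by Theorem~\ref{main}}

Our argument is asymptotic. We have not computed $n_0$, and the value the proof would give is very large. We therefore do not determine the finitely many exceptions, which we expect to be only the classical ones.

\begin{conjecture}\label{conj}
A sharply $4$-transitive set has degree $4$, $5$, $6$ or $11$.
\end{conjecture}

It is shown in~\cite{BQ} that a sharply $4$-transitive set of degree $11$ containing the identity is $M_{11}$, that a sharply $5$-transitive set of degree $12$ containing the identity is $M_{12}$, and that there is no sharply $6$-transitive set of degree $13$. So Conjecture~\ref{conj} would extend Jordan's theorem to sets in every degree.

\subsection{Comments on the proof and structure of the paper}

The essential case is $t=4$ and $n=q+2$ with $q$ odd. We regard the members of $S$ as curves in $\Omega\times\Omega$, and call two of them tangent if they meet in exactly two points. Suppose that $\ell,\ell'\in S$ meet in three points $P_1,P_2,P_3$, and let $C_i$ be the family of their common tangents through $P_i$. If $|C_i|\geq q$, then $C_i$ covers at least about $3/8$ of $\Omega\times\Omega$, so three such families must overlap. On the other hand, a parity count shows that a member of $C_i$ rarely meets a member of $C_j$, unless the two have an abnormally large number of common tangents. Most of the work lies in showing that these abnormal pairs cannot account for the overlap.

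Section~\ref{sec:geometry} sets up the geometry, and Section~\ref{sec:reductions} reduces Theorem~\ref{main} to the essential case. In Section~\ref{sec:tangency} we use the spectrum of the tangency graph to prove a dichotomy: either $|C_i|$ is nearly always close to $q$, or it is often close to $2q$. Section~\ref{sec:frames} contains the parity count and the analysis of the abnormal pairs. In Section~\ref{sec:cutting} we cut each $C_i$ into two parts which rarely take part in the same overlap, and we estimate how much these parts cover. Both sides of the dichotomy are ruled out in Section~\ref{sec:proof}.

\section{Some finite geometry}\label{sec:geometry}

Throughout this section $S$ is a sharply $4$-transitive set on $\Omega$, of degree $n=q+2\geq 5$. The elements of $\Omega\times\Omega$ are called \emph{points}. A \emph{row} (respectively, \emph{column}) consists of the points with a given first (respectively, second) coordinate. Two points are \emph{parallel} if they share a row or a column, and points are \emph{independent} if they are pairwise non-parallel.

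We identify $g\in S$ with its graph $\{(\alpha,\alpha^g)\mid\alpha\in\Omega\}$, which we call a \emph{block}. The numbers of blocks through $1$, $2$, $3$ and $4$ independent points are
\[
q^3-q,\qquad q^2-q,\qquad q-1\qquad\textrm{and}\qquad 1.
\]
In particular, distinct blocks have at most three common points. Two blocks are \emph{tangent} if they have exactly two. We write $S_P$ for the set of blocks through the point $P$.

Let $P,Q$ be independent. The $q^2$ points parallel to neither of them form an affine plane of order $q$, whose lines are the traces of the remaining rows, of the remaining columns and of the blocks through $P$ and $Q$. Let $\Pi(P,Q)$ be its projective completion. A parallel class consisting of blocks is called a \emph{pencil at} $\{P,Q\}$. A pencil has $q$ members, and two distinct blocks through $P$ and $Q$ are tangent if and only if they lie in the same pencil at $\{P,Q\}$.

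An \emph{oval} in a projective plane of order $q$ is a set of $q+1$ points, no three collinear. Each of its points lies on exactly one \emph{tangent line}, that is, a line meeting the oval once. The next lemma is the standard description of the circles of a Minkowski plane.

\begin{lemma}\label{lem:oval}
Let $P$ and $Q=(\alpha,\beta)$ be independent, and let $g$ be a block with $P\in g$ and $Q\notin g$. The points of $g$ in $\Pi(P,Q)$, together with the points at infinity of the rows and of the columns, form an oval. Its tangent lines are the row indexed by $\beta^{g^{-1}}$, the column indexed by $\alpha^g$, and the blocks through $P$ and $Q$ that are tangent to $g$. There are $q-1$ such blocks.
\end{lemma}

\begin{proof}
Exactly two points of $g$ are parallel to $Q$, so $g$ has $q-1$ affine points. It misses the stated row and column, and it meets every other row and column of the affine plane once. A block through $P$ and $Q$ contains neither of the two added points. It meets $g$ in at most two points other than $P$, and these are affine. The assertions follow.
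\end{proof}

We denote this oval by $g$ as well, and we call its tangent row and tangent column its \emph{asymptotes}. Prescribing an asymptote of $g$ amounts to prescribing a point of $g$ parallel to $Q$.

Part (a) of the following lemma is Qvist's theorem~\cite{Qvist}.

\begin{lemma}\label{lem:qvist}
Let $O$ and $O'$ be ovals in a projective plane of order $q$.
\begin{enumerate}[{\rm (a)}]
\item If $q$ is even, the tangent lines of $O$ are concurrent. If $q$ is odd, each point outside $O$ lies on $0$ or $2$ tangent lines of $O$.
\item If $q$ is odd, the number of common tangent lines of $O$ and $O'$ has the same parity as $|O\cap O'|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (b), count the lines through each pair in $O\times O'$. This gives
\[
\sum_{L}|L\cap O|\,|L\cap O'|=(q+1)^2+q|O\cap O'|,
\]
where $L$ runs over all lines. The odd terms on the left come exactly from the common tangent lines.
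\end{proof}

For distinct $\ell,\ell'\in S_P$ and a point $R\neq P$, set
\begin{align*}
C_P(\ell,\ell')&=\{g\in S_P\mid g\textrm{ is tangent to }\ell\textrm{ and to }\ell'\},\\
\nu_P(\ell,\ell';R)&=|\{g\in C_P(\ell,\ell')\mid R\in g\}|.
\end{align*}

\begin{lemma}\label{lem:pencil}
Suppose that $q$ is odd, and let $\ell,\ell'\in S_P$ be distinct.
\begin{enumerate}[{\rm (a)}]
\item The block $\ell$ is tangent to $q^2-1$ blocks of $S_P$. It is tangent to $0$ or $2$ members of any pencil at $\{P,V\}$ to which it does not belong.
\item If $P,Q,Q'$ are distinct and $Q\notin\ell$, then at most two blocks through $P$, $Q$ and $Q'$ are tangent to $\ell$.
\item We have $|C_P(\ell,\ell')|\leq 2q+2$.
\item Suppose that $\ell$ and $\ell'$ are not tangent, and let $g\in C_P(\ell,\ell')$. Then $g\cap\ell\cap\ell'=\{P\}$, and there is a unique $g^*\in C_P(\ell,\ell')\setminus\{g\}$ with $g^*\cap\ell=g\cap\ell$. The blocks $g,g^*,\ell$ lie in one pencil.
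\end{enumerate}
\end{lemma}

\begin{proof}
The blocks of $S_P$ tangent to $\ell$ are the other members of the $q+1$ pencils at $\{P,V\}$ containing $\ell$, where $V\in\ell\setminus\{P\}$. Now take a pencil at $\{P,V\}$ not containing $\ell$. If $V\in\ell$, none of its members is tangent to $\ell$. If $V\notin \ell$, apply Lemma~\ref{lem:qvist}(a) to the oval $\ell$ of $\Pi(P,V)$ and the point at infinity of the pencil. This proves (a). In (b) we may assume that $P,Q,Q'$ are independent, and we apply the same lemma to the point $Q'$ of $\Pi(P,Q)$.

For (c) and (d), sort the members of $C_P(\ell,\ell')$ into the $q+1$ pencils containing $\ell$. If $\ell'$ is not tangent to $\ell$, then by (a) each of these pencils contributes $0$ or $2$ blocks, and the pencil at $\{P,V\}$ contributes none if $V\in\ell'$. If $\ell'$ is tangent to $\ell$, then one pencil contributes $q-2$ blocks and each of the others contributes one.
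\end{proof}

We call $g^*$ the \emph{partner} of $g$. Given two distinct non-tangent blocks $\ell,\ell'\in S_P$, we say that a point is \emph{free} if it lies on neither of them and is parallel to no point of $\ell\cap\ell'$. At most $8n$ points are not free.

\begin{lemma}\label{lem:even}
Suppose that $q$ is odd, and let $\ell,\ell'\in S_P$ be distinct and not tangent. Then $\nu_P(\ell,\ell';R)$ is even for every free point $R$. Each block of $C_P(\ell,\ell')$ has at least $q-5$ free points.
\end{lemma}

\begin{proof}
The ovals $\ell$ and $\ell'$ of $\Pi(P,R)$ have no common asymptote, because no point of $\ell\cap\ell'$ is parallel to $R$. They share two points at infinity and $0$ or $2$ affine points. So Lemma~\ref{lem:qvist}(b) gives the first assertion. A block of $C_P(\ell,\ell')$ has three points in $\ell\cup\ell'$, and at most four further points parallel to a point of $\ell\cap\ell'$.
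\end{proof}

\section{Two reductions}\label{sec:reductions}

The case of even degree is known (compare~\cite{Heise}). We include a short proof.

\begin{proposition}\label{prop:evendegree}
A sharply $4$-transitive set of even degree has degree at most $6$.
\end{proposition}

\begin{proof}
Let $S$ have even degree $n=q+2\geq 6$. After multiplying $S$ by a permutation, we may assume that $1\in S$. Let $h$ be a block tangent to $1$, let $P$ be a common point of $h$ and $1$, and let $Q=(\alpha,\beta)\in h$ with $\alpha\neq\beta$. The asymptotes of the oval $1$ in $\Pi(P,Q)$ meet in $(\beta,\alpha)$, so $(\beta,\alpha)\in h$ by Lemma~\ref{lem:qvist}(a). Hence $h$ is a product of $q/2$ disjoint transpositions.

There are $\binom n2(q-1)$ blocks tangent to $1$, and an ordered pair of disjoint transpositions occurs in at most one of them. Therefore
\[
\binom n2(q-1)\cdot\frac q2\left(\frac q2-1\right)\leq\binom n2\binom q2,
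\]
which gives $q\leq 4$.
\end{proof}

\begin{proposition}\label{prop:reduction}
If the degrees of the sharply $4$-transitive sets are bounded, then Theorem~$\ref{main}$ holds.
\end{proposition}

\begin{proof}
Let $n_1$ be such a bound, and let $S\subseteq\Sym(n)$ be sharply $t$-transitive with $t\geq 4$, so that $|S|=n!/(n-t)!$. If $t\geq n-1$, then $S=\Sym(n)$. If $t=n-2$, then $S$ is a coclique containing half of the vertices of the Cayley graph of $\Sym(n)$ with respect to the transpositions. This graph is connected, regular and bipartite, so $S$ is one of its two sides, that is, a coset of $\Alt(n)$.

Suppose that $t\leq n-3$. The members of $S$ fixing $t-4$ given symbols form a sharply $4$-transitive set on the remaining ones, so $n-t+4\leq n_1$. Any two members of $I=\{1,(1\,2),\ldots,(1\,n)\}$ differ in at most three places, so the sets $Is$ with $s\in S$ are pairwise disjoint. Thus $n\leq(n-t)!\leq(n_1-4)!$.
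\end{proof}

In view of these reductions, we assume from now on, seeking a contradiction, that there is a sharply $4$-transitive set $S$ of degree $n=q+2$ for each $q$ in an infinite set of \emph{odd} integers. Asymptotic notation refers to $q\to\infty$ in this set. All estimates are uniform in the points, blocks and sets of blocks involved, and $q$ is always assumed to be large.

\section{The tangency graph at a point}\label{sec:tangency}

Fix a point $P$ and put $N=|S_P|=q^3-q$. Let $T$ be the adjacency matrix of the tangency relation on $S_P$, which is regular of valency $d=q^2-1$. Define
\[
\mu=\mu_P=(T^2-dI)/q.
\]
Thus $\mu(\ell,\ell')=|C_P(\ell,\ell')|/q$ for $\ell\neq\ell'$, and $0\leq\mu\leq 2+2/q$. We write $\E$ for the average over $S_P\times S_P$, and $\mu(A,B)$ for the average of $\mu$ over $A\times B$. We have $\E\mu=d(d-1)/(qN)=1+o(1)$. Put
\[
\sigma_P=\E(\mu-1)^2,
\]
and note that $\sigma_P\leq 1+o(1)$.

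For $0<\tau<1$, write $T=T_0+T_1$, where $T_0$ is the part of the spectral decomposition of $T$ belonging to the eigenvalues $\lambda$ with $|\lambda|\geq\tau q^2$.

\begin{lemma}\label{lem:spectrum}
We have $\Tr(T^4)=O(q^8)$ and $\Tr(T_1^4)=O(\tau q^8)$. The rank of $T_0$ is $O(\tau^{-3})$, and the diagonal entries of $T_0^2$ are $O(q/\tau^2)$. The implied constants are absolute.
\end{lemma}

\begin{proof}
The matrix $T+(q+1)I$ is the sum of the matrices $vv^{\top}$, where $v$ runs over the characteristic vectors of the pencils at the pairs $\{P,V\}$. Hence every eigenvalue of $T$ is at least $-(q+1)$. By Lemma~\ref{lem:pencil}(c), $\Tr(T^3)\leq Nd(2q+2)$. Therefore
\[
\sum_\lambda|\lambda|^3\leq\Tr(T^3)+2N(q+1)^3=O(q^6),
\]
and the first three assertions follow. A diagonal entry of $T^4$ is at most $d^2+N(2q+2)^2=O(q^5)$. Since $T^4-\tau^2q^4T_0^2$ is positive semidefinite, the last assertion follows too.
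\end{proof}

\begin{lemma}\label{lem:moment}
For all $A,B\subseteq S_P$ we have
\[
q^2\sum_{(\ell,\ell')\in A\times B}\bigl(\mu(\ell,\ell')^2-\mu(\ell,\ell')\bigr)=\sum\nu(\nu-2)+o(q^8).
\]
Here $\nu=\nu_P(\ell,\ell';R)$, and the sum on the right runs over the triples $(\ell,\ell',R)$ with $\ell\in A$, $\ell'\in B$, $\ell\neq\ell'$, $R\neq P$ and $\nu\geq 3$.
\end{lemma}

\begin{proof}
Let $Z$ be the matrix indexed by $S_P$ with zero diagonal and with $Z_{g,g'}=|g\cap g'|-2$ for $g\neq g'$. Its entries lie in $\{-1,0,1\}$. We have $Z=HH^{\top}-J-qI$, where $J$ denotes an all-ones matrix and $H$ is the incidence matrix between $S_P$ and the $(q+1)^2$ points not parallel to $P$. Now
\[
H^{\top}H=(q^2-q)I+(q-1)(J-I)\otimes(J-I),
\]
with tensor factors of size $q+1$. This matrix has the eigenvalue $N$ on the constant vectors, and its other eigenvalues are $0$ and $q^2-1$. As $H$ has constant row and column sums, it follows that $Z$ has operator norm at most $q^2$.

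For $\ell\neq\ell'$ and $C=C_P(\ell,\ell')$, double counting gives
\[
\sum_{R\neq P}\nu=(q+1)|C|,\qquad\sum_{R\neq P}\nu(\nu-1)=|C|(|C|-1)+\sum_{g,g'\in C}Z_{g,g'}.
\]
Let $D_A$ be the diagonal matrix of the characteristic function of $A$, and put $M_A=TD_AT$. Subtract the first identity from the second, and sum over distinct $\ell\in A$ and $\ell'\in B$. We obtain
\begin{equation}\label{eq:moment}
\sum_{\ell\neq\ell'}\sum_{R\neq P}\nu(\nu-2)=q^2\sum_{A\times B}(\mu^2-\mu)+\Tr\bigl(Z(M_A\circ M_B)\bigr)+O(q^7),
\end{equation}
where $\circ$ is the entrywise product. (The trace includes terms with $\ell=\ell'$, which contribute at most $Nd^2=O(q^7)$.)

The terms on the left with $\nu\leq 2$ vanish unless $\nu=1$. By Lemma~\ref{lem:even}, a non-tangent pair $(\ell,\ell')$ has only $O(q)$ points with $\nu=1$, and there are only $O(q^5)$ tangent pairs. So these terms contribute $O(q^7)$.

It remains to show that the trace in Eq.~\eqref{eq:moment} is $o(q^8)$. Let $\|\cdot\|$ be the Frobenius norm. For real symmetric $X$ and $Y$, the Cauchy-Schwarz inequality gives
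\[
\|XD_AY\|^2=\Tr(D_AX^2D_AY^2)\leq\bigl(\Tr(X^4)\Tr(Y^4)\bigr)^{1/2}.
\]
Put $M_A'=T_0D_AT_0$, so that $M_A-M_A'=T_1D_AT+T_0D_AT_1$. By Lemma~\ref{lem:spectrum}, both $\|M_A\|$ and $\|M_A'\|$ are $O(q^4)$, and $\|M_A-M_A'\|=O(\tau^{1/4}q^4)$. The same holds for $B$. Hence the absolute values of the entries of $M_A\circ M_B-M_A'\circ M_B'$ have sum $O(\tau^{1/4}q^8)$.

By the Schur product theorem, $M_A'\circ M_B'$ is positive semidefinite. Its trace is $O(q^5/\tau^4)$, because the diagonal entries of $M_A'$ and $M_B'$ are at most those of $T_0^2$. Using the bounds on the entries and on the norm of $Z$, we get
\[
\Tr\bigl(Z(M_A\circ M_B)\bigr)=O(\tau^{1/4}q^8+q^7/\tau^4).
\]
The choice $\tau=q^{-1/5}$ completes the proof.
\end{proof}

The sum on the right in Lemma~\ref{lem:moment} is non-negative. Roughly speaking, this forbids $\mu$ from taking values strictly between $0$ and $1$, and it leads to the following dichotomy. The partition used in the proof comes from the usual spectral approach to regularity lemmas; compare~\cite{FK,Szegedy}.

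\begin{proposition}\label{prop:dichotomy}
Fix $0<\sigma<1$ and $0<\eps\leq\sigma/10$. If $q$ is large and $\sigma_P\geq\sigma$, then there is a set $A\subseteq S_P$ with $|A|\geq\sigma N/4$ and $\mu(A,A)\geq 2-3\eps$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:spectrum}, $\E(\mu-T_0^2/q)^2=O(\tau)+o(1)$. Moreover, $T_0^2/q$ is the Gram matrix of a family of vectors of length $O(1/\tau)$ in a space of dimension $O(\tau^{-3})$. Choose $\tau$ small in terms of $\eps$, and group these vectors into boundedly many sets of sufficiently small diameter. We obtain a partition of $S_P$ into at most $r=r(\eps)$ parts such that
\[
\E(\mu-\bar\mu)^2\leq\eps^2,
\]
where $\bar\mu$ is the function taking the value $\mu(A',B')$ on each product $A'\times B'$ of two parts.

On such a product, the average of $\mu^2-\mu$ equals $\bar\mu^2-\bar\mu$ plus the average of $(\mu-\bar\mu)^2$. Applying Lemma~\ref{lem:moment} to each product, we get $\E(\bar\mu-\bar\mu^2)_+\leq\eps^2+o(1)$, where $x_+=\max(x,0)$. Let $p$ be the proportion of pairs at which $\bar\mu\leq\eps$. At all other pairs, $(1-\bar\mu)_+\leq(\bar\mu-\bar\mu^2)_+/\eps$. Therefore
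\[
\E(1-\bar\mu)_+\leq p+\eps+o(1).
\]
Since $|\bar\mu-1|\leq 1+o(1)$ and $\E\bar\mu=1+o(1)$, it follows that
\[
\sigma\leq\eps^2+\E(\bar\mu-1)^2\leq\eps^2+2\,\E(1-\bar\mu)_++o(1)\leq 2p+3\eps.
\]

The parts of size less than $\eps N/r$ contain at most $\eps N$ blocks in all. Hence there is a part $B$ with $|B|\geq\eps N/r$ for which the union $A$ of the parts $A'$ with $\mu(A',B)\leq\eps$ satisfies $|A|\geq(p-\eps)N\geq\sigma N/4$. Clearly $\mu(A,B)\leq\eps$.

Finally, $T^2-(d^2/N)J$ is positive semidefinite. Evaluating this form on the sum of the uniform probability vectors of $A$ and $B$, we find that
\[
\mu(A,A)+2\mu(A,B)+\mu(B,B)\geq 4-o(1).
\]
As $\mu(B,B)\leq 2+o(1)$, we conclude that $\mu(A,A)\geq 2-3\eps$.
\end{proof}

It will be important that the lower bound on $|A|$ does not depend on $\eps$. This section has used only the sharply $3$-transitive set $S_P$, and for such sets $\sigma_P$ need not be small. For example, tangent elements of $\PGL_2(q)$ lie in the same coset of $\PSL_2(q)$.

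\section{Common tangents and frames}\label{sec:frames}

The next lemma is where $4$-transitivity enters. It compares ovals of $\Pi(P,Q)$ coming from $S_P$ with ovals coming from $S_Q$. Two such ovals through a given point have at most one common tangent block on average, while parity nearly always forces at least one.

\begin{lemma}\label{lem:excess}
Let $P,Q,R$ be independent, and let $h$ be a block through $Q$ and $R$ but not $P$. Let $G$ be the set of blocks through $P$ and $R$ but not $Q$. For $g\in G$, let $x(g)$ be the number of blocks through $P$ and $Q$ that are tangent to both $g$ and $h$. Then
\[
\sum_{g\in G,\ x(g)\geq 2}x(g)\leq 6q.
\]
\end{lemma}

\begin{proof}
We have $|G|=(q-1)^2$. There are $q-1$ blocks $\ell$ through $P$ and $Q$ tangent to $h$. Each is tangent to exactly $q-1$ blocks through $P$ and $R$: this follows from Lemma~\ref{lem:oval} if $R\notin\ell$, and from the size of a pencil if $R\in\ell$. Thus $\sum_{g\in G}x(g)\leq|G|$.

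Let $g\in G$. The ovals $g$ and $h$ of $\Pi(P,Q)$ share two points at infinity and all the common points of the blocks $g$ and $h$. The latter include $R$, so their number is $1$, $2$ or $3$. By Lemma~\ref{lem:qvist}(b), if $x(g)=0$, then either $g$ is tangent to $h$ or the two ovals have a common asymptote. The first possibility holds for at most $q-1$ blocks $g$, by Lemma~\ref{lem:oval} applied to $h$ in $\Pi(R,P)$. Each of the two asymptotes of $h$ is shared by at most $q-1$ blocks $g$, since it prescribes a third point of $g$.

So $x(g)=0$ for at most $3(q-1)$ blocks, and hence $\sum_{g\in G}(x(g)-1)_+\leq 3(q-1)$. The lemma follows, as $x\leq 2(x-1)$ for $x\geq 2$.
\end{proof}

Put $\delta=1/\log q$. Let $g,g'\in S_P$ be distinct, and let $Q$ be a point independent of $P$ and lying on neither block. We say that $g$ and $g'$ are
\begin{align*}
\textrm{\emph{strongly linked} at $Q$}&\quad\textrm{if }\nu_P(g,g';Q)\geq\delta q,\\
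\textrm{\emph{weakly linked} at $Q$}&\quad\textrm{if }\nu_P(g,g';Q)\geq q^{2/3}.
\end{align*}
The point $P$ will be clear from the context. Strongly linked blocks are weakly linked.

\begin{lemma}\label{lem:links}
Fix $P$ and $g\in S_P$.
\begin{enumerate}[{\rm (a)}]
\item For each $Q$, the number of blocks strongly linked to $g$ at $Q$ is $O(q/\delta^2)$.
\item At most $3/\delta$ of these blocks lie in any one pencil at a pair $\{P,V\}$.
\item For each $g'\neq g$, the number of points at which $g$ and $g'$ are weakly linked is $O(q^{1/3})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be the set of the $q-1$ blocks through $P$ and $Q$ tangent to $g$, and write $\nu(g')=\nu_P(g,g';Q)$. By Lemma~\ref{lem:pencil}(c),
\[
\sum_{g'\neq g}\nu(g')(\nu(g')-1)\leq\sum_{\ell,\ell'\in L,\ \ell\neq\ell'}|C_P(\ell,\ell')|=O(q^3),
\]
which gives (a).

In (b) we may assume that $V\neq Q$, so that at most one member of $L$ lies in the pencil. By Lemma~\ref{lem:pencil}(a), every other member of $L$ is tangent to at most two blocks of the pencil. Hence the sum of $\nu(g')$ over the pencil is at most $3q$.

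For (c), suppose that $g$ and $g'$ are weakly linked at $m=\lceil 3q^{1/3}\rceil$ points. By Lemma~\ref{lem:pencil}(b), any two of these points lie together on at most two blocks of $C_P(g,g')$. Thus $|C_P(g,g')|\geq mq^{2/3}-m(m-1)>2q+2$, a contradiction.
\end{proof}

A \emph{frame} is a tuple $F=(\ell,\ell';P_1,P_2,P_3)$, where $\ell$ and $\ell'$ are distinct blocks meeting in the three points $P_1,P_2,P_3$. The number of frames is
\[
n^2(n-1)^2(n-2)^2(q-1)(q-2)=(1+o(1))q^8.
\]
Given $F$, put $C_i=C_{P_i}(\ell,\ell')$. For $j\neq i$, no block of $C_i$ contains $P_j$, by Lemma~\ref{lem:pencil}(d). Let $\Gamma_{ij}$ be the graph on $C_i$ in which two blocks are adjacent if, as members of $S_{P_i}$, they are strongly linked at $P_j$. Let $\Gamma_i$ be the union of the two graphs $\Gamma_{ij}$.

\begin{lemma}\label{lem:double}
The number of tuples $(F,i,g,g')$ such that $g,g'\in C_i$ are weakly linked at both points $P_j$ with $j\neq i$ is $O(q^{8+2/3})$.
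\end{lemma}

\begin{proof}
There are $O(q^8)$ choices for $i$, $P_i$, $g$ and $g'$. By Lemma~\ref{lem:links}(c), there are then $O(q^{2/3})$ choices for the other two points of the frame. By Lemma~\ref{lem:pencil}(b), at most two choices remain for $(\ell,\ell')$.
\end{proof}

A free point $R$ of a frame is \emph{shared} if it lies on blocks from at least two of $C_1,C_2,C_3$. A shared point $R$ is \emph{regular} if it lies on blocks from exactly two of these families and, for each of these two families $C_i$, the blocks of $C_i$ through $R$ form a clique of $\Gamma_i$. The other shared points are \emph{irregular}.

\begin{proposition}\label{prop:regular}
The number of pairs $(F,R)$, where $R$ is an irregular point of the frame $F$, is $o(q^{10})$.
\end{proposition}

\begin{proof}
First we count the pairs $(F,R)$, with $R$ free, for which the following holds for some $i\neq j$: the point $R$ lies on a block $h\in C_j$ and on two distinct blocks $g,g'\in C_i$ that are not adjacent in $\Gamma_{ij}$.

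Fix $i$, $j$, the independent points $P=P_i$, $Q=P_j$ and $R$, and the block $h$. There are $O(q^8)$ ways to do so, and $F$ is then determined by $(\ell,\ell')$. In the notation of Lemma~\ref{lem:excess}, we have $g,g'\in G$, and both $\ell$ and $\ell'$ are counted by $x(g)$ and by $x(g')$. The number of pairs $(\ell,\ell')$ for which $x(g)$ or $x(g')$ is less than $\sqrt\delta\,q$ is at most
\[
\sum_{g\in G,\ 2\leq x(g)<\sqrt\delta\,q}x(g)^2\leq 6\sqrt\delta\,q^2.
\]
By the same lemma, at most $6/\sqrt\delta$ blocks $g\in G$ have $x(g)\geq\sqrt\delta\,q$. Two such blocks that are not strongly linked at $Q$ allow fewer than $\delta^2q^2$ pairs $(\ell,\ell')$, so there are at most $36\delta q^2$ further pairs. The total count is $O(\sqrt\delta\,q^{10})=o(q^{10})$.

Any remaining irregular point $R$ lies on blocks from all three families, and the blocks of $C_1$ through $R$ form a clique of both $\Gamma_{12}$ and $\Gamma_{13}$. By Lemma~\ref{lem:even} there are at least two such blocks. Two blocks of $C_1$ have at most two free points in common, so Lemma~\ref{lem:double} bounds the number of these pairs $(F,R)$ by $O(q^{8+2/3})$.
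\end{proof}

We now show that a block and its partner are poorly connected in $\Gamma_i$. The reason is that partners are tangent, and tangent pairs are too few to carry many links.

\begin{proposition}\label{prop:walks}
Fix $k\geq 3$ and $i\in\{1,2,3\}$. The number of tuples $(F,g_0,\ldots,g_k)$ such that $g_0,\ldots,g_k$ is a walk in $\Gamma_i$ and $g_k=g_0^*$ is $o(q^{k+8})$.
\end{proposition}

\begin{proof}
We may take $i=1$. We begin with the walks lying in $\Gamma_{12}$; those lying in $\Gamma_{13}$ are treated in the same way.

Suppose that $g_0$ and $g_k$ are weakly linked at $P_2$. There are $O(q^2)$ choices for $P_1$ and $O(q^5)$ for the tangent pair $(g_0,g_k)$ in $S_{P_1}$. By Lemma~\ref{lem:links}(c), there are then $O(q^{1/3})$ choices for $P_2$. The block $\ell$ is determined, as the member through $P_2$ of the pencil containing $g_0$ and $g_k$. There are $O(q)$ choices for $\ell'\in C_{P_1}(g_0,g_k)$, which fixes $F$, and $O(q^{k-1})$ choices for $g_1,\ldots,g_{k-1}\in C_1$. The total is $O(q^{k+7+1/3})$.

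Suppose that $g_0$ and $g_k$ are not weakly linked at $P_2$. There are $O(q^7)$ choices for $(P_1,P_2,g_0)$ and, by Lemma~\ref{lem:links}(a), $O((q/\delta^2)^{k-1})$ for $g_1,\ldots,g_{k-1}$. There are $q-1$ choices for $\ell$, which passes through $P_1$ and $P_2$ and is tangent to $g_0$. The block $g_k$ lies in the pencil containing $\ell$ and $g_0$, and it is strongly linked to $g_{k-1}$ at $P_2$. So Lemma~\ref{lem:links}(b) leaves at most $3/\delta$ choices for it. Finally, there are fewer than $q^{2/3}$ choices for $\ell'$. The total is $O(q^{k+7+2/3}/\delta^{2k-1})$.

To deal with the other walks, let $N_j(v)$ be the neighbourhood of $v$ in $\Gamma_{1j}$, and put
\[
m_1(F)=\sum_{v,w\in C_1}|N_2(v)\cap N_3(w)|,\qquad m_2(F)=\sum_{v,w\in C_1}|N_2(v)\cap N_3(w)|^2.
\]
The sum $\sum_Fm_2(F)$ counts the tuples $(F,v,w,g,g')$ with $g,g'\in N_2(v)\cap N_3(w)$. Those with $g=g'$ number $O(q^{11})$. By Lemma~\ref{lem:double}, those with $g,g'$ weakly linked at both $P_2$ and $P_3$ number $O(q^{10+2/3})$.

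If $g\neq g'$ are not weakly linked at $P_2$, we choose $(P_1,P_2,v)$ in $O(q^7)$ ways, then $(g,g')$ in $O(q^2/\delta^4)$ ways, then $(\ell,\ell')$ in at most $q^{4/3}$ ways, and then $w$ in $O(q)$ ways. This gives $O(q^{11+1/3}/\delta^4)$ tuples, and the same bound holds with $P_3$ in place of $P_2$. Hence $\sum_Fm_2(F)=o(q^{12})$. Since there are $O(q^{10})$ triples $(F,v,w)$, the Cauchy-Schwarz inequality yields
\begin{equation}\label{eq:mixed}
\sum_Fm_1(F)=o(q^{11}).
\end{equation}

A walk in $\Gamma_1$ lying in neither $\Gamma_{12}$ nor $\Gamma_{13}$ has two consecutive edges, one in $\Gamma_{12}$ and the other in $\Gamma_{13}$. Given $F$, there are $O(m_1(F))$ choices for the three vertices involved and for their position. As $k\geq 3$, one of the two end positions is not among these three, and the block there is the partner of the block at the other end. This leaves $O(q^{k-3})$ choices, and Eq.~\eqref{eq:mixed} completes the proof.
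\end{proof}

\section{Cutting and covering}\label{sec:cutting}

The following lemma is a form of the standard decomposition of a dense graph into well-connected pieces. A \emph{balanced cut} of a set of size $s$ is a partition $U\cup U'$ with $s/3\leq|U|\leq s/2$.

\begin{lemma}\label{lem:cut}
For each $0<\eta<1$ there exist $k_0\geq 3$ and $c>0$ with the following property. Let $\Gamma$ be a graph on $s\geq 2$ vertices, and let $v\mapsto v^*$ be a permutation of its vertices. Then one of the following holds:
\begin{enumerate}[{\rm (1)}]
\item there is a balanced cut crossed by at most $\eta s^2$ edges;
\item for some $3\leq k\leq k_0$, there are at least $cs^k$ walks $v_0,\ldots,v_k$ with $v_k=v_0^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the trivial partition of the vertex set. Whenever a part can be divided into non-empty sets $X,Y$ joined by fewer than $\eta|X||Y|$ edges, divide it. When this process stops, at most $\eta s^2$ edges join distinct parts. If every part has size at most $2s/3$, then some union of parts has size between $s/3$ and $2s/3$, and (1) holds.

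Otherwise there is a part $W$ of size $m>2s/3$, and we work in the graph induced on $W$. Every division $W=X\cup Y$ is crossed by at least $\eta|X||Y|$ edges. In particular, all valencies are at least $\eta m/2$.

Fix $u\in W$ and put $\theta=\eta^2/4$. Let $X_1$ be the neighbourhood of $u$, and obtain $X_{j+1}$ from $X_j$ by adding every vertex with at least $\theta m$ neighbours in $X_j$. If $Y=W\setminus X_j$, then at least $2\theta m|Y|$ edges join $X_j$ to $Y$, so at least $\theta|Y|$ vertices are added. Once $|Y|\leq\eta m/4$, all the remaining vertices are added. Thus $X_{k_1}=W$ for some $k_1$ depending only on $\eta$.

Let $w_k(u,u')$ be the number of walks of length $k$ from $u$ to $u'$. Induction on $j$ shows that $\sum_{k=1}^{j}w_k(u,u')/m^{k-1}\geq\theta^{j-1}$ for all $u'\in X_j$. Take $j=k_1$, and sum over the neighbours $u$ of $v$ and the neighbours $u'$ of $v'$. We get
\[
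\sum_{k=3}^{k_1+2}\frac{w_k(v,v')}{m^{k-1}}\geq\theta^{k_1}\qquad\textrm{for all }v,v'\in W.
\]
More than $s/3$ vertices $v\in W$ have $v^*\in W$. Summing over these, with $v'=v^*$, gives (2) with $k_0=k_1+2$.
\end{proof}

\begin{proposition}\label{prop:goodframes}
Fix $0<\eta<1$. All but $o(q^8)$ frames have both of the following properties:
\begin{enumerate}[{\rm (a)}]
\item there are at most $\eta q^2$ irregular points;
\item each $C_i$ with $|C_i|\geq q$ has a balanced cut crossed by at most $\eta|C_i|^2$ edges of $\Gamma_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows from Proposition~\ref{prop:regular}. If a frame fails (b), then by Lemma~\ref{lem:cut} it has, for some $i$ and some $3\leq k\leq k_0$, at least $cq^k$ walks of length $k$ in $\Gamma_i$ joining partners. By Proposition~\ref{prop:walks}, there are $o(q^8)$ such frames.
\end{proof}

Given a frame and $U\subseteq C_i$, let $\cov(U)$ be the number of free points lying on a block of $U$.

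\begin{lemma}\label{lem:cover}
There is an absolute constant $0<\eps_0<1$ such that the following hold for every frame, when $q$ is large.
\begin{enumerate}[{\rm (a)}]
\item If $|C_i|=mq$, then $\cov(C_i)\geq\frac18(5m-2m^2)q^2-O(q)$.
\item If $|C_i|\geq(2-\eps_0)q$ and $U\cup U'$ is a balanced cut of $C_i$, then
\[
\cov(U)+\cov(U')\geq\left(\frac23+\frac1{200}\right)q^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_i=U\cup U'$ be any partition, with $|U|=mq$ and $|U'|=m'q$. For a free point $R$, let $a=a(R)$ and $a'=a'(R)$ be the numbers of blocks of $U$ and of $U'$ through $R$. By Lemma~\ref{lem:even}, $a+a'$ is even and each block of $C_i$ has at least $q-5$ free points. Two blocks of $C_i$ share at most two free points. Summing over the free points, we therefore have
\begin{equation}\label{eq:sums}
\sum a\geq mq^2-O(q),\qquad\sum a(a-1)\leq 2m^2q^2,\qquad\sum aa'\leq 2mm'q^2,
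\end{equation}
and similarly for $a'$. Define
\[
\varphi(a)=\frac{5a-a(a-1)}8,\qquad\psi(a)=\frac{17a-5a(a-1)}{24}.
\]
Their values on the non-negative integers are given in Table~\ref{table1}.

\begin{table}[ht]
\begin{tabular}{cccccccc}\hline
$a$&$0$&$1$&$2$&$3$&$4$&$5$&$\geq 6$\\\hline
$\varphi(a)$&$0$&$5/8$&$1$&$9/8$&$1$&$5/8$&$\leq 0$\\
$\psi(a)$&$0$&$17/24$&$1$&$7/8$&$1/3$&$-5/8$&$<0$\\\hline
\end{tabular}
\caption{The values of $\varphi$ and $\psi$}\label{table1}
\end{table}

For (a), take $U=C_i$. Then $a$ is even, so $\cov(C_i)\geq\sum\varphi(a)$, and Eq.~\eqref{eq:sums} gives the result.

For (b), let $z\in\{0,1,2\}$ be the number of positive integers among $a$ and $a'$, so that $\sum z=\cov(U)+\cov(U')$. Since $a$ and $a'$ have the same parity, Table~\ref{table1} shows that
\[
z\geq\varphi(a)+\varphi(a')-\frac{aa'}{36}\qquad\textrm{and}\qquad z\geq\psi(a)+\varphi(a').
\]
By Eq.~\eqref{eq:sums}, we get $\sum z\geq\max(f_1,f_2)q^2-O(q)$, where
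\begin{align*}
f_1&=\frac{5m-2m^2}8+\frac{5m'-2m'^2}8-\frac{mm'}{18},\\
f_2&=\frac{17m-10m^2}{24}+\frac{5m'-2m'^2}8.
\end{align*}
Suppose that $m+m'=2$. For a balanced cut we have $m=1-e$ and $m'=1+e$ with $0\leq e\leq 1/3$, and then
\[
f_1=\frac23+\frac1{36}-\frac{4e^2}9,\qquad f_2=\frac23+\frac{e(3-8e)}{12}.
\]
Thus $f_1\geq 2/3+1/108$ for $e\leq 1/6$, and $f_2\geq 2/3+1/108$ for $1/6\leq e\leq 1/3$. In general $2-\eps_0\leq m+m'\leq 2+2/q$, so (b) follows by uniform continuity once $\eps_0$ is small enough.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

Let $\bar\sigma$ be the average of $\sigma_P$ over all $n^2$ points. After passing to a subsequence of the values of $q$, we may assume that either $\bar\sigma\to 0$ or $\bar\sigma$ is bounded away from $0$. We rule out both possibilities.

\begin{proposition}\label{prop:case1}
It is not possible that $\bar\sigma\to 0$.
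\end{proposition}

\begin{proof}
Suppose that $\bar\sigma\to 0$. For each $i$, a triple $(P_i,\ell,\ell')$ belongs to at most two frames. Hence
\[
\sum_F\left(\frac{|C_i|}q-1\right)^2\leq 2N^2\sum_P\sigma_P=o(q^8).
\]

Next we count the edges $\{g,g'\}$ of $\Gamma_{ij}$ over all frames. Given $P_i$, $P_j$, $g$ and $g'$, there are at most $\nu(\nu-1)\leq 2\nu(\nu-2)$ choices for $(\ell,\ell')$, where $\nu=\nu_{P_i}(g,g';P_j)\geq\delta q\geq 3$. Apply Lemma~\ref{lem:moment} with $A=B=S_{P_i}$, and with $(g,g',P_j)$ in the role of $(\ell,\ell',R)$. Since $\E(\mu_P^2-\mu_P)=\sigma_P+o(1)$, the total number of edges is at most
\[
2\sum_P(\sigma_P+o(1))q^8=o(q^{10}).
\]

By these two estimates and Proposition~\ref{prop:regular}, there is a frame in which each $C_i$ has $(1+o(1))q$ members, each $\Gamma_i$ has $o(q^2)$ edges, and there are $o(q^2)$ irregular points. By Lemma~\ref{lem:even}, a regular point lies on both ends of an edge of some $\Gamma_i$, and each edge accounts for at most two free points. So this frame has $o(q^2)$ shared points, and
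\[
\cov(C_1)+\cov(C_2)+\cov(C_3)\leq(1+o(1))q^2.
\]
By Lemma~\ref{lem:cover}(a), the left-hand side is at least $(9/8-o(1))q^2$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:case2}
It is not possible that $\bar\sigma$ is bounded away from $0$.
\end{proposition}

\begin{proof}
Suppose that $\bar\sigma\geq 2\sigma$ for a fixed $0<\sigma<1$. Put $\gamma=\sigma^2/8$, let $\eps_0$ be as in Lemma~\ref{lem:cover}, and put $\eps=\gamma^6\eps_0/50$. Note that $\eps\leq\sigma/10$.

We first show that many frames have three large families. As $\sigma_P\leq 2$, at least $\sigma n^2/2$ points $P$ have $\sigma_P\geq\sigma$. For each of them, let $A_P\subseteq S_P$ be the set given by Proposition~\ref{prop:dichotomy}. For the other points, put $A_P=\emptyset$. Then $\sum_P|A_P|\geq\gamma n^2N=\gamma n|S|$, so a block lies on average in at least $\gamma n$ of the sets $A_P$. By convexity,
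\[
\sum|A_{P_1}\cap A_{P_2}\cap A_{P_3}|\geq(\gamma^3-o(1))q^7,
\]
where the sum runs over the ordered triples of independent points. There are at most $n^6$ such triples. By convexity again, at least $(\gamma^6-o(1))q^8$ frames satisfy $\ell,\ell'\in A_{P_1}\cap A_{P_2}\cap A_{P_3}$.

If $A_P\neq\emptyset$, the non-negative function $2+2/q-\mu_P$ has average at most $4\eps$ on $A_P\times A_P$. So at most $4\eps N^2/\eps_0$ pairs in $A_P\times A_P$ have $\mu_P<2-\eps_0$. Hence, among the frames just found, the number with $|C_i|<(2-\eps_0)q$ for some $i$ is at most
\[
3\cdot 2\cdot n^2\cdot\frac{4\eps N^2}{\eps_0}\leq\frac{\gamma^6q^8}2.
\]
Thus a positive proportion of all frames have $|C_i|\geq(2-\eps_0)q$ for $i=1,2,3$.

Put $\eta=10^{-4}$, and choose one of these frames with the two properties in Proposition~\ref{prop:goodframes}. Let $C_i=U_i\cup U_i'$ be the balanced cuts that it provides, and put
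\[
\Sigma=\sum_{i=1}^3\bigl(\cov(U_i)+\cov(U_i')\bigr).
\]
By Lemma~\ref{lem:cover}(b), we have $\Sigma\geq 2.015\,q^2$.

Call a free point \emph{bad} if it is irregular, or if it lies on both ends of an edge of some $\Gamma_i$ joining $U_i$ to $U_i'$. The number of bad points is at most
\[
\eta q^2+3\cdot 2\cdot\eta(2q+2)^2\leq 26\eta q^2,
\]
and each is counted at most six times in $\Sigma$.

Every other free point $R$ is counted at most twice. This is clear if $R$ is not shared. If $R$ is shared, then it is regular, so it lies on blocks from exactly two families $C_i$. In each of these, the blocks through $R$ form a clique of $\Gamma_i$ with no edge crossing the cut. They therefore lie all in $U_i$ or all in $U_i'$. We conclude that
\[
\Sigma\leq 2n^2+4\cdot 26\eta q^2=(2.0104+o(1))q^2,
\]
a contradiction.
\end{proof}

Propositions~\ref{prop:case1} and~\ref{prop:case2} refute the assumption made at the end of Section~\ref{sec:reductions}. Thus sharply $4$-transitive sets exist in only finitely many odd degrees, and Theorem~\ref{main} follows from Propositions~\ref{prop:evendegree} and~\ref{prop:reduction}.

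\end{document}
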